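\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Fano manifolds with the cohomology ring of a complete flag manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Fano manifold whose integral cohomology ring is isomorphic to that of a complete flag manifold $G/B$ is isomorphic to $G/B$. This is the analogue, for every semisimple group $G$, of Fujita's conjecture on projective space. For groups of types $A$ and $C$, the Picard lattice with its top intersection form already suffices. As an application, we obtain results of Hirzebruch--Kodaira type for K\"ahler manifolds homeomorphic to $G/B$.
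\end{abstract}

\section{Introduction}

By theorems of Hirzebruch--Kodaira \cite{HK} and Yau \cite{Yau}, a compact K\"ahler manifold homeomorphic to $\PP^n$ is biholomorphic to $\PP^n$. Brieskorn \cite{Bri} obtained a similar result for quadrics. These arguments use the Pontryagin classes. Fujita \cite{Fuj} conjectured that among Fano manifolds the integral cohomology ring alone characterizes $\PP^n$, and proved this for $n\leq 5$. The same question can be asked for any rational homogeneous space. The answer is not always positive, because the Grassmannian of lines on a five-dimensional quadric degenerates smoothly to a nonhomogeneous Fano manifold \cite{PP}.

For complete flag manifolds $G/B$, the closest result we know is due to Weber and Wi\'sniewski \cite{WW}: in a connected smooth family of Fano manifolds that contains $G/B$, all members are isomorphic. In such a family the first Chern class and the nef cone are constant. An abstract isomorphism of cohomology rings comes with no information about either.

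Here we answer Fujita's question affirmatively for all complete flag manifolds. Theorem \ref{thm:main} states that a Fano manifold with the integral cohomology ring of $G/B$ is isomorphic to $G/B$, without any assumption on characteristic classes. If $G$ is a product of special linear and symplectic groups, it is enough to know the intersection numbers of divisors. In Section \ref{sec:kahler} we drop the Fano condition and study K\"ahler manifolds homeomorphic to $G/B$. Our results there are partial: in even complex dimension we do not exclude examples with nef canonical bundle.

We follow \cite{WW} in using the cohomology ring to bound the fibers of contractions, and in concluding with the characterization of flag manifolds by Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW}. Two observations replace the family. First, the Killing form gives a \emph{definite} quadratic relation in cohomology. It forces the fibers of every elementary contraction to have dimension at most one, wherever the nef cone lies. Second, Poincar\'e duality in $K$-theory shows that the ring determines the parity of the first Chern class, even when it is not generated in degree two.

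\section{Preliminaries}

All manifolds are connected, and dimensions are complex. For a compact complex manifold $X$ of dimension $n$, the \emph{volume polynomial} is
\[
\vol_X\colon H^2(X,\RR)\longrightarrow \RR,\qquad x\longmapsto \int_X x^n .
\]
We call it \emph{harmonic} if it is annihilated by the Laplace operator of some Euclidean inner product on $H^2(X,\RR)$. If $X$ is projective and $H^2(X,\cO_X)=0$, then every class in $H^2(X,\ZZ)$ is the first Chern class of an algebraic line bundle. This applies to Fano manifolds, for which $\Pic(X)=H^2(X,\ZZ)$.

An \emph{elementary contraction} of a projective manifold $X$ is the contraction $\varphi\colon X\to Y$ of a $K_X$-negative extremal ray. One exists whenever $K_X$ is not nef, and $\varphi^*\Pic(Y)$ consists exactly of the line bundles of degree zero on the ray \cite[Theorem 3.7]{KM}. A \emph{smooth $\PP^1$-fibration} is a smooth morphism all of whose fibers are isomorphic to $\PP^1$. We need the following two theorems.

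\begin{thm}[Ando \cite{Ando}, Wi\'sniewski \cite{Wis}]\label{thm:AW}
Let $\varphi\colon X\to Y$ be an elementary contraction of a projective manifold, with all fibers of dimension at most one. Then $Y$ is smooth, and $\varphi$ is either a conic bundle or the blow-up of a smooth subvariety of codimension two.
\end{thm}

\begin{thm}[Occhetta, Sol\'a Conde, Watanabe, Wi\'sniewski \cite{OSWW}]\label{thm:OSWW}
A Fano manifold all of whose elementary contractions are smooth $\PP^1$-fibrations is a complete flag manifold.
\end{thm}

Let $G$ be a simply-connected semisimple complex algebraic group with Borel subgroup $B$, and put $F=G/B$ and $n=\dim F$. We identify $H^2(F,\ZZ)$ with the weight lattice $\Lambda$, so that the dominant weights are the nef classes. Let $\rho\in\Lambda$ be the sum of the fundamental weights. Then $c_1(F)=2\rho$, and
\begin{equation}\label{eq:weyl}
\chi(F,\lambda)=\prod_{\alpha>0}\frac{\langle\lambda+\rho,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle},
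\qquad
\vol_F(\lambda)=n!\prod_{\alpha>0}\frac{\langle\lambda,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle},
\end{equation}
see \cite{BH}. Each coroot is conjugate under the Weyl group $W$ to a simple coroot, and hence is a primitive element of $\Lambda^*=H_2(F,\ZZ)$.

By Borel \cite{Bor}, $H^*(F,\QQ)$ is the quotient of the symmetric algebra of $\Lambda\otimes\QQ$ by the ideal generated by the $W$-invariants of positive degree. In particular, the rational Pontryagin class $\prod_{\alpha>0}(1+\alpha^2)$ of $F$ equals $1$. Also, if $e_1,\ldots,e_r$ is an orthonormal basis of $\Lambda\otimes\RR$ for a $W$-invariant inner product, then
\begin{equation}\label{eq:killing}
e_1^2+\cdots+e_r^2=0\quad\text{in } H^4(F,\RR).
\end{equation}
If $G$ is a product of groups $\SL_m$ and $\Sp_{2m}$, the integral cohomology ring is generated in degree two \cite{Bor}. This fails for other groups.

In contrast, the Grothendieck group $K(F)$ is generated by line bundles for every $G$, see \cite{Pit,Ste}. It is a free abelian group whose image under the Chern character spans $H^*(F,\QQ)$. The pairing
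\begin{equation}\label{eq:pairing}
K(F)\times K(F)\longrightarrow\ZZ,\qquad (\xi,\eta)\longmapsto\int_F\ch(\xi)\ch(\eta)\td(F)
\end{equation}
is unimodular, since the structure sheaves of the Schubert varieties and of the opposite Schubert varieties form two bases that pair by a unitriangular matrix \cite{Brion}.

\section{Contractions and the first Chern class via cohomology}\label{sec:main}

This section is devoted to the following characterizations of complete flag manifolds.

\begin{thm}\label{thm:main}
Let $X$ be a Fano manifold.
\begin{enumerate}[label=(\alph*)]
\item $X$ is a complete flag manifold if and only if $\vol_X$ is harmonic and $X$ contains no rational curve $C$ with $-K_X\cdot C=1$.
\item If $H^*(X,\ZZ)\cong H^*(G/B,\ZZ)$ as graded rings, then $X\cong G/B$.
\item Let $G$ be a product of groups $\SL_m$ and $\Sp_{2m}$. If some isomorphism of abelian groups $\Pic(G/B)\to\Pic(X)$ identifies the volume polynomials, then $X\cong G/B$.
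\end{enumerate}
\end{thm}

The fibers of a smooth proper family over a connected base are diffeomorphic, so part (b) contains the theorem of Weber and Wi\'sniewski. It also has the following consequence.

\begin{cor}
A Fano manifold homotopy equivalent to $G/B$ is isomorphic to $G/B$. In particular, let $\omega$ be a symplectic form on the smooth manifold $G/B$ whose first Chern class is a positive multiple of $[\omega]$. Then every complex structure compatible with $\omega$ is biholomorphic to the standard one.
\end{cor}

\begin{rem}
Parts (b) and (c) fail without the Fano condition: the Hirzebruch surface $\mathbb{F}_2$ is diffeomorphic to $\PP^1\times\PP^1$, and its anticanonical bundle is nef and big. The Fano surface $\mathbb{F}_1$ has the rational cohomology ring of $\PP^1\times\PP^1$ and the harmonic volume polynomial $x^2-y^2$. Thus integer coefficients are needed in (b), and the condition on curves is needed in (a). The analogue of (c) for $\PP^n$ is false for $n\geq 3$, as a smooth sextic in $\PP(1,\ldots,1,2,3)$ shows.
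\end{rem}

We first turn harmonicity into a relation in cohomology.

\begin{lem}\label{lem:relation}
Let $X$ be a projective manifold of dimension $n$ with $H^2(X,\cO_X)=0$. Then $\vol_X$ is harmonic if and only if $H^2(X,\RR)$ has a basis $e_1,\ldots,e_r$ with $\sum_i e_i^2=0$ in $H^4(X,\RR)$.
\end{lem}

\begin{proof}
For $n=1$ both conditions hold, so let $n\geq 2$. Given a basis $e_1,\ldots,e_r$, put $q=\sum_i e_i^2$ and let $\Delta$ be the Laplace operator for which this basis is orthonormal. Then
\[
(\Delta\vol_X)(x)=n(n-1)\int_X q\,x^{n-2}.
\]
Hence $q=0$ implies $\Delta\vol_X=0$. Conversely, if $\Delta\vol_X=0$, then polarization gives
\begin{equation}\label{eq:numerical}
\int_X q\,x_1\cdots x_{n-2}=0\qquad\text{for all } x_1,\ldots,x_{n-2}\in H^2(X,\RR).
\end{equation}
For $n\leq 3$, Poincar\'e duality yields $q=0$.

Let $n\geq 4$, and let $h$ be an ample class. By \eqref{eq:numerical}, the class $q\,h^{n-3}$ pairs trivially with $H^2(X,\RR)$, so it vanishes. Thus $q$ is a real primitive class of type $(2,2)$. As $q\,h^{n-4}$ is a sum of products of $n-2$ classes of degree two, \eqref{eq:numerical} also gives $\int_X q^2h^{n-4}=0$. The Hodge--Riemann relations now imply $q=0$.
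\end{proof}

\begin{prop}\label{prop:contraction}
Let $X$ be a projective manifold with $H^2(X,\cO_X)=0$ and harmonic volume polynomial, and let $\varphi\colon X\to Y$ be an elementary contraction. Then all fibers of $\varphi$ have dimension at most one, and $Y$ is smooth. If $X$ contains no rational curve of anticanonical degree one, then $\varphi$ is a smooth $\PP^1$-fibration.
\end{prop}

\begin{proof}
Suppose that a fiber contains an irreducible surface $S$, and consider the symmetric bilinear form
\[
b(x,y)=\langle xy,[S]\rangle
\]
on $H^2(X,\RR)$. This space is spanned by divisor classes, so $\varphi^*\Pic(Y)$ spans a hyperplane in it. Since $\varphi(S)$ is a point, the hyperplane lies in the radical of $b$. On the other hand $b(h,h)>0$ for an ample class $h$. Therefore $b$ is positive semidefinite of rank one, and $\sum_i b(e_i,e_i)>0$ for every basis $e_1,\ldots,e_r$. For the basis of Lemma \ref{lem:relation} this sum is zero, a contradiction.

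Hence Theorem \ref{thm:AW} applies. A nontrivial fiber of a blow-up in codimension two is a rational curve of anticanonical degree one, and so is a line in a singular fiber of a conic bundle. If there are no such curves, then $\varphi$ is a conic bundle without singular fibers.
\end{proof}

We can now prove part (a) of Theorem \ref{thm:main}. If $X$ satisfies the two conditions, it is a complete flag manifold by Proposition \ref{prop:contraction} and Theorem \ref{thm:OSWW}. Conversely, $\vol_F$ is harmonic by \eqref{eq:killing} and Lemma \ref{lem:relation}, and all anticanonical degrees on $F$ are even because $c_1(F)=2\rho$.

For parts (b) and (c) we have to exclude curves of anticanonical degree one. We do so by showing that the first Chern class is even.

\begin{prop}\label{prop:parity}
Let $X$ be a projective manifold with $H^2(X,\cO_X)=0$, and assume one of the following:
\begin{enumerate}[label=(\roman*)]
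\item $H^*(X,\ZZ)\cong H^*(F,\ZZ)$ as graded rings.
\item $G$ is a product of groups $\SL_m$ and $\Sp_{2m}$, and some isomorphism $\Lambda\to H^2(X,\ZZ)$ identifies $\vol_F$ with $\vol_X$.
\end{enumerate}
Then $c_1(X)$ is divisible by $2$ in $H^2(X,\ZZ)$.
\end{prop}

\begin{proof}
In case (i) we identify the two rings, and regard $\td(X)$ as an element of $H^*(F,\QQ)$. The functionals $\int_X$ and $\int_F$ agree up to sign. Every $\lambda\in\Lambda$ is the first Chern class of a line bundle on $X$, so the Riemann--Roch theorem on $X$ gives
\[
\int_F e^\lambda\td(X)=\pm\chi(X,\lambda)\in\ZZ .
\]
Since line bundles generate $K(F)$, the homomorphism $\xi\mapsto\int_F\ch(\xi)\td(X)$ takes integer values on all of $K(F)$. By the unimodularity of \eqref{eq:pairing}, there is an $\eta\in K(F)$ with
\[
\int_F\ch(\xi)\td(X)=\int_F\ch(\xi)\ch(\eta)\td(F)\qquad\text{for all }\xi\in K(F).
\]
The classes $\ch(\xi)$ span $H^*(F,\QQ)$, so Poincar\'e duality implies
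\[
\td(X)=\ch(\eta)\td(F).
\]
In degree zero this says that $\eta$ has rank one. In degree two it then reads $\tfrac12c_1(X)=c_1(\eta)+\rho$, and the right hand side lies in $\Lambda$.

In case (ii) we identify $H^2(X,\ZZ)$ with $\Lambda$. The manifolds $X$ and $F$ have the same dimension $n$ and, by polarization, the same intersection numbers of divisors. Put $\delta=\tfrac12c_1(X)-\rho\in\Lambda\otimes\QQ$. By Riemann--Roch,
\[
P(\lambda)=\chi(X,\lambda)-\chi(F,\lambda)
\]
is an integer-valued polynomial on $\Lambda$ of degree at most $n-1$, whose homogeneous part of degree $n-1$ is $\int_F\delta\lambda^{n-1}/(n-1)!$. Taking finite differences of $P$ in directions $\lambda_1,\ldots,\lambda_{n-1}\in\Lambda$, we obtain
\[
\int_F\delta\,\lambda_1\cdots\lambda_{n-1}\in\ZZ .
\]
For the groups in question, the products $\lambda_1\cdots\lambda_{n-1}$ generate $H^{2n-2}(F,\ZZ)$. Integral Poincar\'e duality therefore gives $\delta\in\Lambda$.
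\end{proof}

It remains to see that the volume polynomial determines the group.

\begin{lem}\label{lem:group}
Let $F=G/B$ and $F'=G'/B'$ be complete flag manifolds. If there is an isomorphism $\psi\colon\Lambda\to\Lambda'$ with $\vol_{F'}\circ\psi=\pm\vol_F$, then $F\cong F'$.
\end{lem}

\begin{proof}
By \eqref{eq:weyl} and unique factorization, the coroots of $G$ are exactly the primitive elements of $\Lambda^*$ that divide $\vol_F$. The same holds for $G'$. Thus the linear isomorphism $\psi^*$ maps the set of coroots of $G'$ onto that of $G$. The two coroot systems are therefore isomorphic, and so are $G$ and $G'$.
\end{proof}

Now let $X$ be as in part (b) or (c) of Theorem \ref{thm:main}. In both cases an isomorphism $\Lambda\to H^2(X,\ZZ)$ identifies $\vol_X$ with $\pm\vol_F$, so $\vol_X$ is harmonic. By Proposition \ref{prop:parity}, every curve in $X$ has even anticanonical degree. Part (a) shows that $X$ is a complete flag manifold, and Lemma \ref{lem:group} shows that it is $G/B$. This proves Theorem \ref{thm:main}.

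\section{K\"ahler structures on flag manifolds}\label{sec:kahler}

Propositions \ref{prop:contraction} and \ref{prop:parity} do not require $X$ to be Fano. To apply them to an arbitrary K\"ahler manifold with the cohomology of $F=G/B$, we first determine its Hodge structure.

\begin{lem}\label{lem:kahler}
Let $X$ be a compact K\"ahler manifold with $H^*(X,\ZZ)\cong H^*(F,\ZZ)$ as graded rings. Then $X$ is projective, $H^i(X,\cO_X)=0$ for $i>0$, and every elementary contraction of $X$ is a smooth $\PP^1$-fibration.
\end{lem}

\begin{proof}
Let $z\in S^1$ act on $H^{p,q}(X)$ by $z^{p-q}$. This defines an action on $H^2(X,\RR)$ that preserves $\vol_X$. Since $S^1$ is connected, the dual action preserves each of the finitely many real lines spanned by the linear factors of $\vol_X$. A circle acts trivially on a real line, and by \eqref{eq:weyl} these lines span the dual space. Hence $H^2(X,\RR)$ is of type $(1,1)$, and $X$ is projective by Kodaira's theorem. As the rational cohomology is generated in degree two, we have $H^{p,q}(X)=0$ for $p\neq q$. The last claim follows from Propositions \ref{prop:parity} and \ref{prop:contraction}.
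\end{proof}

\begin{thm}\label{thm:kahler}
Let $X$ be a compact K\"ahler manifold homeomorphic to $F=G/B$, and let $n=\dim F$.
\begin{enumerate}[label=(\alph*)]
\item Either $X$ is the projectivization of a rank two vector bundle over a projective manifold $Y$, or $n$ is even and $K_X$ is nef with $K_X^n=2^nn!$.
\item If $n$ is odd and $X$ admits a K\"ahler--Einstein metric, then $X\cong G/B$.
\item If $G$ is simple of rank two and $K_X$ is not nef, then one can take $Y=G/P$ in (a), where $P$ is a maximal parabolic subgroup. In particular, $X$ is rational.
\end{enumerate}
\end{thm}

\begin{proof}
We identify the cohomology rings by means of the homeomorphism. By Lemma \ref{lem:kahler} and Proposition \ref{prop:parity}, we can write $c_1(X)=2\mu$ with $\mu\in\Lambda$. Rational Pontryagin classes are topological invariants \cite{Nov}, so those of $X$ vanish and $\td(X)=e^\mu$. As in \cite{HK}, we apply Riemann--Roch to obtain
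\begin{equation}\label{eq:RR}
\chi(X,\lambda)=\frac{\vol_X(\lambda+\mu)}{n!},\qquad \vol_X(\mu)=n!\,\chi(X,\cO_X)=n!.
\end{equation}
Hence $K_X^n=(-2)^nn!$. If $K_X$ is nef, this forces $n$ to be even. Otherwise there is an elementary contraction $\varphi\colon X\to Y$, which is a smooth $\PP^1$-fibration by Lemma \ref{lem:kahler}. A line bundle of class $\mu$ has degree one on the fibers, so $X$ is the projectivization of its direct image. This proves (a).

If $X$ is K\"ahler--Einstein, then either $X$ is Fano or $K_X$ is nef. We have just seen that the latter is impossible for odd $n$, so (b) follows from Theorem \ref{thm:main}.

For (c), first let $G=\SL_3$. Then $Y$ is a simply-connected projective surface with $b_2(Y)=1$, so $Y\cong\PP^2$ by \cite{Yau}.

In the remaining cases $G=\Sp_4$ and $G=G_2$, the dimension $n-1$ of $Y$ is odd. By \eqref{eq:RR} the weight $\mu$ is regular. We choose the positive roots so that $\mu$ is dominant. Then $\langle\mu,\alpha^\vee\rangle\geq\langle\rho,\alpha^\vee\rangle$ for all $\alpha>0$. Since $|\vol_F(\mu)|=n!$, equation \eqref{eq:weyl} gives $\mu=\rho$. It follows that $\vol_X=\vol_F$ and $\chi(X,\lambda)=\chi(F,\lambda)$ for all $\lambda\in\Lambda$.

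Let $C\in\Lambda^*$ be the class of a fiber of $\varphi$. Then $\langle\rho,C\rangle=1$, and $\vol_X$ vanishes on the hyperplane $C^\perp$, which is spanned by classes pulled back from $Y$. Thus $C$ is a coroot of height one, that is, a simple coroot. Therefore $\Pic(Y)$ is generated by the fundamental weight $\varpi$ orthogonal to $C$. Let $G/P$ be the homogeneous space of Picard number one with ample generator $\varpi$. Then
\[
\chi(Y,t\varpi)=\chi(X,t\varpi)=\chi(F,t\varpi)=\chi(G/P,t\varpi)\qquad\text{for all } t\in\ZZ.
\]
Comparing leading coefficients, we see that $\varpi^{n-1}$ has the same positive degree on $Y$ as on $G/P$. Since $n-1$ is odd, $\varpi$ is the ample generator of $\Pic(Y)$. Comparing the next coefficients shows that $Y$ is Fano, with the same index as $G/P$.

If $G/P$ is $\PP^3$ or a quadric, then $Y\cong G/P$ by the theorem of Kobayashi and Ochiai \cite{KO}, which says that a Fano $m$-fold of index $m+1$ is a projective space and one of index $m$ is a quadric. Otherwise $G/P$ is the adjoint variety of $G_2$. By Mukai \cite{Muk} and Mella \cite{Mel}, this is the only Fano fivefold of Picard number one, index three and degree $18$, so again $Y\cong G/P$. Finally, a projective bundle over a rational variety is rational.
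\end{proof}

\begin{rem}
Our arguments do not decide whether the second alternative in Theorem \ref{thm:kahler}(a) occurs. For $G=\SL_2\times\SL_2$ this is Hirzebruch's question whether a surface of general type can be homeomorphic to $S^2\times S^2$.
\end{rem}

\end{document}
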